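\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\newcommand*{\Cst}{\textup C^*}
\newcommand*{\Mult}{\mathcal M}
\newcommand*{\UM}{\mathcal{UM}}
\newcommand*{\Mloc}{\mathcal M_{\mathrm{loc}}}
\newcommand*{\Hils}{\mathfrak H}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\braket}[2]{\langle#1{\mid}#2\rangle}
\newcommand*{\ima}{\textup i}
\newcommand*{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
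\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Local multipliers, pure outerness and aperiodicity]{Pedersen's problem on local multipliers, pure outerness and aperiodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{derivation; local multiplier algebra; injective envelope; aperiodic; properly outer; purely outer; topologically free}
\subjclass[2020]{Primary 46L57; Secondary 46L40, 46L55}

\begin{document}

\begin{abstract}
We prove that every derivation of the local multiplier algebra $\Mloc(A)$ of a separable $\Cst$-algebra $A$ is inner. This answers a question of Pedersen from 1978. More generally, $\Mloc(A)$ contains every unitary of the injective envelope that normalises it. Hence a group action on $\Mloc(A)$ is aperiodic if and only if it is pointwise purely outer. Without separability, the answer to Pedersen's question is negative: we construct a derivation that no local multiplier implements. We also construct an outer, universally weakly inner automorphism of a simple, unital, nuclear $\Cst$-algebra. As a result, we determine all implications between five classical non-triviality conditions for automorphisms of arbitrary $\Cst$-algebras. No axioms beyond ZFC are used.
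\end{abstract}

\maketitle

\section{Introduction}

The ideal structure of a crossed product by a discrete group is under control when the automorphisms involved are far from inner. Elliott \cite{El80}, Kishimoto \cite{Ki81,Ki82} and Olesen and Pedersen \cite{OP2,OP3} found several ways to make this precise. Kwa\'sniewski and Meyer \cite{KM} compared these conditions and carried most of them over to Fell bundles. For separable $\Cst$-algebras, topological freeness, aperiodicity and proper outerness coincide. The most elementary condition, pure outerness, is strictly weaker. The reason is that a derivation may be outer on every non-zero ideal, see \cite[Example~2.14]{KM}. Derivations play the same role in the recent criteria for simplicity and primality of crossed products in \cite{GU,KKS}.

The local multiplier algebra $\Mloc(A)$ was invented to remove this obstruction. It is the inductive limit of the multiplier algebras of the essential ideals of $A$. Extending results of Sakai \cite{Sa} for simple algebras and of Elliott \cite{El76} for AF-algebras, Pedersen \cite{Pe78} proved that each derivation of a separable $\Cst$-algebra $A$ becomes inner in $\Mloc(A)$. His work led to two questions, which motivate much of the monograph \cite{AM}. Is every derivation of $\Mloc(A)$ inner? And does Pedersen's theorem hold without separability?

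The first question would have a positive answer if $\Mloc(A)$ were always simple or an AW$^*$-algebra. This is not so, and $\Mloc(\Mloc(A))$ may even differ from $\Mloc(A)$ for separable $A$, see \cite{AM06,AFM}. Positive answers were known under extra assumptions. For instance, Somerset \cite{So} treats separable unital algebras whose primitive ideal space contains a dense $G_\delta$-set of closed points, and Gogi\'c \cite{Go} treats algebras with only finite-dimensional irreducible representations. To our knowledge, both questions have remained open in general. We answer both of them.

Our main results are as follows. Let $A$ be separable and let $I(A)$ be its injective envelope. If a unitary in $I(A)$ normalises $\Mloc(A)$, then it belongs to $\Mloc(A)$ (Theorem~\ref{thm:normaliser}). Therefore, \emph{all derivations of $\Mloc(A)$ are inner} (Theorem~\ref{thm:derivation}). Moreover, pure outerness, proper outerness and Kishimoto's condition are equivalent for all automorphisms of $\Mloc(A)$, whether or not they preserve $A$ (Theorem~\ref{thm:outer}). If $A$ is also prime, then every pointwise outer action on $\Mloc(A)$ is aperiodic, just as for simple $\Cst$-algebras (Corollary~\ref{cor:actions}).

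The second question has a negative answer. There is a $\Cst$-algebra $A$ on a separable Hilbert space with \emph{a derivation that is not inner in $\Mloc(A)$} (Theorem~\ref{thm:counter}). The exponential of this derivation generates a pointwise properly outer action of $\Z$ for which $A$ does not detect ideals in $A\rtimes\Z$. There is also a simple, unital, nuclear $\Cst$-algebra with an outer automorphism that is universally weakly inner (Theorem~\ref{thm:weakly}). Kishimoto \cite{Ki81} showed that this cannot happen for separable algebras. Together with one more example, we obtain that none of the implications
\begin{multline*}
\text{topologically non-trivial}\Rightarrow\text{purely universally weakly outer}\\
\Rightarrow\text{Kishimoto's condition}\Rightarrow\text{properly outer}\Rightarrow\text{purely outer}
\end{multline*}
can be reversed (Theorem~\ref{thm:strict}). In particular, the hypothesis on the coefficient algebra cannot be dropped from \cite[Theorem~6.6]{OP3} or from the equivalence of aperiodicity and topological freeness in \cite{KM}. The closest earlier examples that we know are counterexamples to Naimark's problem with outer automorphisms. Farah and Hirshberg \cite{FH} build these using Jensen's diamond principle, following Akemann and Weaver \cite{AW}.

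The difficulty in the first question is that $\Mloc(A)$ is rarely separable. An automorphism moves each multiplier of an ideal close to a multiplier of a smaller ideal, but that smaller ideal depends on the element. We remove this dependence by Baire category in the strict topology. Then we assemble an implementing multiplier by integrating over random signs. Category and measurable selection are used in a related way in Farah's work on the Calkin algebra \cite{Fa}. Our positive results concern automorphisms; we do not extend them to general Hilbert bimodules over $\Mloc(A)$.

Section~\ref{sec:prelim} recalls local multipliers and the non-triviality conditions. Section~\ref{sec:normaliser} proves the theorem on normalisers, and Section~\ref{sec:applications} applies it to derivations and group actions. Sections \ref{sec:counter} and~\ref{sec:weakly} contain the non-separable examples.

\section{Local multipliers and non-triviality conditions}
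\label{sec:prelim}

Ideals are closed and two-sided. We write $\Mult(J)$ for the multiplier algebra of $J$, $\UM(J)$ for its unitary group, and $J_1$ for the closed unit ball of $J$.

We need some standard facts about the injective envelope $I(A)$ of a $\Cst$-algebra $A$, see \cite{Ha79,Ha82,FP}. It is a monotone complete $\Cst$-algebra, and automorphisms of $A$ extend uniquely to it. The commutant of $A$ in $I(A)$ is the centre of $I(A)$. If $J$ is an ideal in $A$, then the supremum of an increasing approximate unit of $J$ is a central projection $z_J\in I(A)$, and $I(J)=z_JI(A)$. All central projections arise in this way, and $z_J=1$ if and only if $J$ is essential. It follows that
\begin{equation}
\label{eq:norm}
\norm{yz_J}=\sup_{a\in J_1}\norm{ya}=\sup_{a,b\in J_1}\norm{bya}\qquad\text{for all }y\in I(A).
\end{equation}
We identify
\[
\Mult(J)=\{y\in z_JI(A)\mid yJ+Jy\subseteq J\}.
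\]
So $z_V\Mult(J)\subseteq\Mult(V)$ for ideals $V\subseteq J$. The algebra $\Mloc(A)$ is the closure in $I(A)$ of the directed union of $\Mult(J)$ for the essential ideals $J$. It contains $\Mult(J)$ for every ideal $J$ because $J+J^\bot$ is essential. Hence it contains the centre of $I(A)$. Its injective envelope is $I(A)$.

Each non-zero ideal $L$ of $z_J\Mloc(A)$ satisfies $L\cap J\neq0$. Indeed, $L$ contains a non-zero $y\in\Mult(J')$ for some essential ideal $J'$, and then $0\neq y(J\cap J')\subseteq L\cap J$ by \eqref{eq:norm}.

\begin{definition}[see {\cite[Section~2]{KM}}]
An automorphism $\alpha$ of $A$ is \emph{topologically non-trivial} if its fixed points in the spectrum $\widehat A$ form a set with empty interior. It satisfies \emph{Kishimoto's condition} if
\[
\inf\{\norm{ab\alpha(a)}\mid a\in D^+,\ \norm a=1\}=0
\]
for all $b\in A$ and all non-zero hereditary subalgebras $D\subseteq A$. Now let $J$ run through the non-zero $\alpha$-invariant ideals. We call $\alpha$ \emph{purely outer} if no $\alpha|_J$ is implemented by a unitary in $\Mult(J)$, and \emph{purely universally weakly outer} if no $\alpha|_J$ is implemented by a unitary in $J^{**}$. We call it \emph{properly outer} if $\norm{\alpha|_J-\Ad_u}=2$ for all $J$ and all $u\in\UM(J)$. It is \emph{universally weakly inner} if a unitary in $A^{**}$ implements it.

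An action of a discrete group has one of these properties \emph{pointwise} if $\alpha_g$ has it for all $g\neq e$. It is \emph{aperiodic} if it satisfies Kishimoto's condition pointwise. A subalgebra $A\subseteq B$ \emph{detects ideals} if $A\cap L\neq0$ for all non-zero ideals $L$ of $B$.
\end{definition}

\begin{theorem}[{\cite[Theorem~7.4]{Ha85}, \cite[Theorem~2.1]{Ki82}}]
\label{thm:classical}
Let $C$ be a $\Cst$-algebra and $\alpha\in\Aut(C)$. The following are equivalent:
\begin{enumerate}
\item the Borchers spectrum of $\alpha$ is $\{1\}$;
\item the extension of $\alpha$ to $I(C)$ is inner;
\item there are an $\alpha$-invariant hereditary subalgebra $D$ that generates an essential ideal and a $^*$-derivation $\delta$ of $D$ with $\alpha|_D=\exp\delta$.
\end{enumerate}
Kishimoto's condition fails for $\alpha$ if and only if these conditions hold for the restriction of $\alpha$ to some non-zero invariant ideal.
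\end{theorem}

Derivations of $\Cst$-algebras are bounded and preserve ideals. A $^*$-derivation $\delta$ of $D$ has the form $\delta=\ima[h,\cdot\,]$ with $h\in D^{**}$ and $0\le h\le\norm\delta$, see \cite[Theorem~8.6.5]{Pe79}. So the next, well known lemma applies when $\alpha|_D=\exp\delta$.

\begin{lemma}
\label{lem:extend}
Let $\alpha\in\Aut(C)$, let $D\subseteq C$ be an invariant hereditary subalgebra, and let $L$ be the ideal it generates. Assume that a unitary $v_0\in D^{**}$ implements $\alpha|_D$. There is a unitary $\tilde v\in L^{**}$ with $\tilde vc=\alpha(c)\tilde v$ for $c\in C$ and $\tilde vd=v_0d$ for $d\in D$.
\end{lemma}

\begin{proof}
Work in the universal representation of $C$ on $\Hils$, and let $p$ be the unit of $D^{**}$. Put $\tilde v(c\xi)\defeq\alpha(c)v_0\xi$ for $c\in C$, $\xi\in p\Hils$. This preserves inner products because $v_0^*\alpha(c)v_0=pcp$. So it defines a unitary on $\overline{L\Hils}$, which we extend by zero. It commutes with $C'$ and has the required properties.
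\end{proof}

\begin{proposition}
\label{pro:chain}
Each of the following conditions on $\alpha\in\Aut(A)$ implies the next one:
\begin{enumerate}
\item $\alpha$ is topologically non-trivial;
\item $\alpha$ is purely universally weakly outer;
\item $\alpha$ satisfies Kishimoto's condition;
\item $\alpha$ is properly outer;
\item $\alpha$ is purely outer.
\end{enumerate}
If $A$ is separable, then \textup{(1)--(4)} are equivalent.
\end{proposition}

\begin{proof}
Theorem~\ref{thm:classical} and Lemma~\ref{lem:extend} give (2)$\Rightarrow$(3). For (3)$\Rightarrow$(4), see \cite[Example~2.2]{KM22}. The rest is in \cite[Theorem~2.13]{KM}.
\end{proof}

\section{Normalisers of the local multiplier algebra}
\label{sec:normaliser}

\begin{theorem}
\label{thm:normaliser}
Let $A$ be a separable $\Cst$-algebra and let $v\in I(A)$ be a unitary with $v\Mloc(A)v^*=\Mloc(A)$. Then $v\in\Mloc(A)$.
\end{theorem}

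Throughout this section, we fix such $A$ and $v$ and put $M\defeq\Mloc(A)$ and $\alpha\defeq\Ad_v$. Ideals are ideals of $A$ unless we say otherwise, distances are taken in $I(A)$, and $0<\eps\le1/2$. Everything proved for $v$ applies to $v^*$ as well.

We shall use a standard fact about approximate units. If $e$ is a positive element of a $\Cst$-algebra $C$, then the ideal generated by $e$ has an approximate unit of elements $xx^*=\sum x_ix_i^*$, where $x=(x_1,\dotsc,x_k)$ is a row with entries in $\overline{Ce}$ and $\norm x\le1$. If $C\subseteq M$ and $ee'=e$, then such a row satisfies
\begin{equation}
\label{eq:row}
vxx^*=\sum_i\alpha(x_i)\cdot ve'\cdot x_i^*.
\end{equation}

The first step adapts the spectral argument of Sakai and Pedersen.

\begin{lemma}
\label{lem:into_M}
Each non-zero ideal $J$ contains a non-zero ideal $L$ such that $\dist(va,M)\le\eps\norm a$ for all $a\in L$.
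\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:classical} to $\alpha^{-1}\in\Aut(M)$ and multiply the resulting subalgebra by $z_J$. This gives a non-zero invariant hereditary subalgebra $D\subseteq z_JM$ with $\alpha^{-1}|_D=\exp\delta$. Let $r\defeq\norm\delta$ and write $\delta=\ima[h,\cdot\,]$ with $h\in D^{**}$, $0\le h\le r$.

The norm of $\delta$ equals its spectral radius because $\delta$ generates a group of isometries. The Arveson spectrum of this group is symmetric, so it contains $r$. Pick $y\neq0$ in the spectral subspace of $D$ for $[r-\eps,r]$. It shifts the spectral subspaces of $h$ upwards by at least $r-\eps$. Hence it annihilates the spectral projection of $h$ for $(\eps,\infty)$. Choose positive contractions $e,e'\in\Cst(y^*y)$ with $ee'=e\neq0$. Then $\norm{he'}\le\eps$.

Lemma~\ref{lem:extend} gives $\tilde v\in M^{**}$ with $\tilde vm=\alpha^{-1}(m)\tilde v$ for $m\in M$ and $\norm{\tilde ve'-e'}\le\eps$. By injectivity, the inclusion of $M$ extends to a unital completely positive map $\Theta\colon M^{**}\to I(A)$. This is an $M$-bimodule map. Thus $\zeta\defeq v\Theta(\tilde v)$ commutes with $M$. So it is central in $I(A)$ and belongs to $M$. We get
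\[
\dist(ve',M)\le\norm{ve'-\zeta e'}=\norm{\Theta(e'-\tilde ve')}\le\eps.
\]
By \eqref{eq:row}, $\dist(va,M)\le\eps\norm a$ for all $a$ in the ideal of $M$ generated by $e$. Let $L$ be its intersection with $J$.
\end{proof}

The next lemma provides the uniformity on which the proof rests.

\begin{lemma}
\label{lem:uniform}
Let $L$ be a non-zero ideal with an approximate unit $(u_n)_{n\ge1}$. There are a non-zero ideal $V\subseteq L$ and an index $N$ such that
\[
\dist(\alpha(m)z_V,\Mult(V))\le\eps\norm m
\]
for all $m\in\Mult(L)$ with $mu_N=u_Nm=0$.
\end{lemma}

\begin{proof}
The primitive ideal space of $L$ is second countable. So there is a countable family $\mathcal V$ of non-zero ideals in $L$ such that each non-zero ideal in $L$ contains a member of $\mathcal V$. The groups $\UM(L)$ and $\UM(V)$ are Polish in their strict topologies. For $V\in\mathcal V$, let
\[
S_V\defeq\{u\in\UM(L)\mid\norm{\alpha(u)z_V-k}\le\eps/4\text{ for some }k\in\UM(V)\}.
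\]
By \eqref{eq:norm},
\begin{equation}
\label{eq:lsc}
\norm{\alpha(m)z_V-k}=\sup_{a,b\in V_1}\norm{bv(ma)-(bk)va}
\end{equation}
for $m\in\Mult(L)$, $k\in\Mult(V)$. This is lower semicontinuous in $(m,k)$ for the strict topologies. Thus $S_V$ is the projection of a closed set. So it is analytic and has the Baire property \cite[Theorem~21.6]{Ke}.

The sets $S_V$ cover $\UM(L)$. Indeed, if $u\in\UM(L)$, then $\alpha(u)+1-z_L$ is a unitary in $M$. It is within $\eps/4$ of a unitary multiplier of some essential ideal $J'$. Then $u\in S_V$ for each $V\subseteq L\cap J'$.

Hence some $S_V$ is not meagre. By Pettis' Theorem \cite[Theorem~9.9]{Ke}, $S_V^{-1}S_V$ is a strict neighbourhood of the unit. For large $N$, it contains all $u\in\UM(L)$ with $uu_N=u_N=u_Nu$. These unitaries therefore satisfy $\dist(\alpha(u)z_V,\Mult(V))\le\eps/2$. A self-adjoint contraction $m\in\Mult(L)$ with $mu_N=0$ is the imaginary part of such a unitary, namely, of $(z_L-m^2)^{1/2}+\ima m$. Splitting a general $m$ into real and imaginary parts finishes the proof.
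\end{proof}

We need this estimate for rows of any length. The passage from near inclusions to rows is known from perturbation theory, see \cite{CSSW}. We include the argument.

\begin{lemma}
\label{lem:rows}
Let $C_0\subseteq C$ be a unital inclusion of $\Cst$-algebras and let $\varrho\colon T\to C$ be a $^*$-homomorphism with $\dist(\varrho(t),C_0)\le\eps\norm t$ for all $t\in T$. If $x$ is a finite row over $T$ with $\norm x\le1$, then $\varrho(x)$ has distance at most $5\eps$ from the rows over $C_0$.
\end{lemma}

\begin{proof}
Let $\omega$ be a functional of norm one on the rows over $C$ that vanishes on the rows over $C_0$. Extending it to matrices, we may write $\omega(c)=\sum_i\braket{\xi}{\pi(c_i)\eta_i}$ for a unital representation $\pi$ of $C$ and vectors with $\norm\xi\le1$ and $\sum\norm{\eta_i}^2\le1$. Let $p$ be the projection onto $\overline{\pi(C_0)\xi}$. It commutes with $\pi(C_0)$, and $p\xi=\xi$, $p\eta_i=0$. So the derivation $\partial(t)\defeq[\pi\varrho(t),p]$ has norm at most $2\eps$, and
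\[
\abs{\omega(\varrho(x))}=\Bigl|\sum_i\braket{\partial(x_i^*)\xi}{\eta_i}\Bigr|\le\Bigl(\sum_i\norm{\partial(x_i^*)\xi}^2\Bigr)^{1/2}.
\]
The noncommutative little Grothendieck inequality \cite[Appendix]{Haa} gives states $\varphi_1,\varphi_2$ on $T$ with $\norm{\partial(t)\xi}^2\le4\eps^2(\varphi_1(t^*t)+\varphi_2(tt^*))$ for all $t\in T$. Each $t$ is a limit of elements $s\abs t$ with $s\in T_1$. So the Leibniz rule gives
\[
\norm{\partial(t)\xi}\le2\eps\norm{\pi\varrho(t)\xi}+2\eps\bigl((\varphi_1+\varphi_2)(t^*t)\bigr)^{1/2}.
\]
Since $\sum x_ix_i^*\le1$, we get $\abs{\omega(\varrho(x))}\le2\eps(1+\sqrt2)\le5\eps$. Now use the Hahn--Banach Theorem.
\end{proof}

\begin{lemma}
\label{lem:into_K}
Each non-zero ideal $J$ contains a non-zero ideal $K$ such that $\dist(va,K)\le\eps\norm a$ and $\dist(av,K)\le\eps\norm a$ for all $a\in K$.
\end{lemma}

\begin{proof}
The first estimate passes to smaller ideals: multiply on the right by an approximate unit. The second one is the first one for $v^*$. So it suffices to achieve the first estimate, with $14\eps$ in place of $\eps$.

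Choose $L\subseteq J$ by Lemma~\ref{lem:into_M}, and an approximate unit of $L$ with $u_{n+1}u_n=u_n$. Choose $V$ and $N$ by Lemma~\ref{lem:uniform}. Then
\[
T\defeq\{t\in V\mid tu_N=u_Nt=0\}
\]
is a hereditary subalgebra of $A$. If $T\neq0$, pick positive contractions $e,e'\in T$ with $ee'=e\neq0$, and let $V'\subseteq V$ be the ideal generated by $e$. If $T=0$, put $e=e'=0$ and $V'\defeq V$. Since $u_{N+1},e'\in L$, there are an essential ideal $J'$ and $c,c'\in\Mult(J')$ with
\[
\norm{vu_{N+1}-c}\le2\eps,\qquad\norm{ve'-c'}\le2\eps.
\]
Put $K\defeq V'\cap J'$. This is non-zero.

Let $a\in K_1$. Then $vu_{N+1}a$ is within $2\eps$ of $ca\in K$. It remains to treat $vb$ for $b\defeq(1-u_{N+1})a$. The element $bb^*$ lies in $T\cap V'$, which is the ideal of $T$ generated by $e$. So $b$ is a limit of elements $xx^*b$ for contractive rows $x$ over $\overline{Te}$. By \eqref{eq:row}, $vxx^*b$ is within $2\eps$ of $\sum_i\alpha(x_i)\cdot c'x_i^*b$. The column $(c'x_i^*b)_i$ has entries in $K$ and norm at most $2$. By Lemma~\ref{lem:rows}, the row $\alpha(x)z_V$ has distance at most $5\eps$ from the rows over $\Mult(V)$. Since $\Mult(V)K\subseteq K$, we get $\dist(vb,K)\le12\eps$.
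\end{proof}

So $v$ almost multiplies $K$. This gives a bound for each off-diagonal corner of $v$ with respect to an approximate unit, but these bounds are not summable. We get around this by using Lemma~\ref{lem:uniform} a second time.

\begin{lemma}
\label{lem:glue}
Each non-zero ideal $J$ contains a non-zero ideal $V$ with $\dist(vz_V,\Mult(V))\le43\eps$.
\end{lemma}

\begin{proof}
Choose $K\subseteq J$ by Lemma~\ref{lem:into_K}, and an approximate unit of $K$ with $u_{n+1}u_n=u_n$. After passing to a subsequence,
\begin{equation}
\label{eq:corners}
\norm{(1-u_{n+1})vu_n}\le2\eps,\qquad\norm{u_nv(1-u_{n+1})}\le2\eps
\end{equation}
for all $n$. Put $u_n\defeq0$ for $n\le0$ and
\[
g_n\defeq(u_n-u_{n-1})^{1/2},\qquad g_n'\defeq u_{n+1}-u_{n-2},\qquad g_n''\defeq u_{n+2}-u_{n-3}.
\]
Then $g_n'g_n=g_n$. Since $g_n'=u_{n+1}(1-u_{n-2})$, \eqref{eq:corners} implies $\norm{(1-g_n'')vg_n'}\le4\eps$. Choose $c_n\in K$ with $\norm{vg_n'-c_n}\le2\eps$ and put $k_n\defeq g_n''c_n$. Then
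\begin{equation}
\label{eq:kn}
\norm{k_n}\le2,\qquad\norm{k_n-vg_n'}\le6\eps.
\end{equation}

Apply Lemma~\ref{lem:uniform} to $K$ and $(u_n)$ to get $V\subseteq K$ and $N$. Let $\Omega$ be the compact group of sign sequences $\sigma=(\sigma_n)_{n\ge N+2}$ with its Haar probability measure. Define
\[
G_\sigma\defeq\sum_{n\ge N+2}\sigma_ng_n,\qquad Y_\sigma\defeq\sum_{n\ge N+2}\sigma_nk_ng_n.
\]
We have $g_ng_m=0$ for $\abs{n-m}\ge2$ and $g_n''g_m''=0$ for $\abs{n-m}\ge6$. So all finite subsums are bounded by $2$ and $12$, respectively. Each $u_m$ annihilates all but finitely many terms on both sides. Hence both series converge strictly in $\Mult(K)$, uniformly in $\sigma$. Thus $G_\sigma$ and $Y_\sigma$ are strictly continuous in $\sigma$.

Since $G_\sigma u_N=u_NG_\sigma=0$, for each $\sigma$ there is $m_\sigma\in\Mult(V)$ with
\begin{equation}
\label{eq:select}
\norm{\alpha(G_\sigma)z_V-m_\sigma}\le3\eps.
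\end{equation}
This forces $\norm{m_\sigma}\le4$. The ball of radius $4$ in $\Mult(V)$ is Polish in the strict topology, and \eqref{eq:select} is a closed condition on the pair $(\sigma,m_\sigma)$ by \eqref{eq:lsc}. The Jankov--von Neumann Theorem allows us to choose $\sigma\mapsto m_\sigma$ measurable for the completed Haar measure, see \cite[Theorems 18.1 and~21.10]{Ke}. For $a\in V$, the Bochner integrals
\[
wa\defeq\int_\Omega m_\sigma Y_\sigma a\,d\sigma,\qquad aw\defeq\int_\Omega am_\sigma Y_\sigma\,d\sigma
\]
exist in the separable Banach space $V$. They define $w\in\Mult(V)$.

Let $a,b\in V_1$. By \eqref{eq:select}, $\alpha(b)wa$ is within $36\eps$ of
\[
\int_\Omega\alpha(bG_\sigma)Y_\sigma a\,d\sigma=\sum_{n\ge N+2}\alpha(bg_n)k_ng_na.
\]
Here the integrand is a product of two series that converge in norm, uniformly in $\sigma$. The row $(\alpha(bg_n))_n$ and the column $(g_na)_n$ are contractions. So by \eqref{eq:kn}, the last sum is within $6\eps$ of
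\[
\sum_{n\ge N+2}\alpha(bg_n)vg_na=\alpha(b)v(1-u_{N+1})a.
\]
Put $y\defeq v(1-u_{N+1})z_V-w$. We have shown that $\norm{bv^*ya}=\norm{\alpha(b)ya}\le42\eps$ for all $a,b\in V_1$. Hence $\norm y\le42\eps$ by \eqref{eq:norm}. Finally, $\dist(vu_{N+1},K)\le\eps$ and $Kz_V\subseteq\Mult(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:normaliser}}]
Choose a maximal family of mutually orthogonal, non-zero ideals $V_j$ for which there are $w_j\in\Mult(V_j)$ with $\norm{vz_{V_j}-w_j}\le44\eps$. By Lemma~\ref{lem:glue}, $V\defeq\bigoplus V_j$ is essential. The bounded family $(w_j)$ defines $w\in\Mult(V)\subseteq M$, and $\norm{v-w}\le44\eps$ by \eqref{eq:norm}. Since $\eps$ is arbitrary, $v\in M$.
\end{proof}

\section{Application to derivations and group actions}
\label{sec:applications}

\begin{theorem}
\label{thm:derivation}
If $A$ is a separable $\Cst$-algebra, then every derivation of $\Mloc(A)$ is inner.
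\end{theorem}

\begin{proof}
Let $M\defeq\Mloc(A)$. It suffices to treat a $^*$-derivation $\delta=\ima[h,\cdot\,]$ with $h=h^*\in M^{**}$. It is known that $\delta$ becomes inner in the injective envelope \cite{HOS}. Namely, let $\Theta\colon M^{**}\to I(A)$ be a unital completely positive extension of the inclusion of $M$ and put $k\defeq\Theta(h)$. Then $\delta(m)=\ima[k,m]$ for $m\in M$ because $\Theta$ is an $M$-bimodule map. For real $t$, the unitary $\exp(\ima tk)$ implements $\exp(t\delta)\in\Aut(M)$. So it belongs to $M$ by Theorem~\ref{thm:normaliser}. Differentiating at $t=0$ gives $k\in M$.
\end{proof}

\begin{theorem}
\label{thm:outer}
Let $A$ be separable and $\alpha\in\Aut(\Mloc(A))$. The following are equivalent:
\begin{enumerate}
\item $\alpha$ satisfies Kishimoto's condition;
\item $\alpha$ is properly outer;
\item $\alpha$ is purely outer;
\item there is no $\alpha$-invariant central projection $z\neq0$ such that $\alpha$ is inner on $z\Mloc(A)$.
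\end{enumerate}
\end{theorem}

\begin{proof}
In view of Proposition~\ref{pro:chain}, only (4)$\Rightarrow$(1) needs a proof. Suppose that (1) fails. By Theorem~\ref{thm:classical}, there is a non-zero invariant ideal $L$ in $M\defeq\Mloc(A)$ such that the extension of $\alpha$ to $I(L)=z_LI(M)$ is implemented by a unitary $v_0\in I(L)$. The projection $z\defeq z_L$ is central in $I(M)=I(A)$. So it lies in $M$, and it is $\alpha$-invariant. The unitary $v_0+1-z$ normalises $M$. By Theorem~\ref{thm:normaliser}, $v_0\in zM$. So (4) fails.
\end{proof}

\begin{corollary}
\label{cor:actions}
Let $A$ be separable. An action of a discrete group $G$ on $\Mloc(A)$ is aperiodic if and only if it is pointwise purely outer. If $A$ is prime, this holds if and only if the action is pointwise outer. For such an action, $\Mloc(A)$ detects ideals in $\Mloc(A)\rtimes_{\mathrm r}G$.
\end{corollary}

\begin{proof}
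Apply Theorem~\ref{thm:outer} to each $\alpha_g$ with $g\neq e$. If $A$ is prime, then $0$ and $1$ are the only central projections. The last claim follows from \cite[Theorem~2.18]{KM}.
\end{proof}

\section{A derivation that no local multiplier implements}
\label{sec:counter}

We enlarge the example of Elliott described in \cite[Example~2.14]{KM}. The new generators destroy all multipliers that could approximate the generator of the derivation. They are chosen by diagonalising along an almost disjoint family, as in the familiar constructions of non-normal locally compact spaces.

Let $S$ be the set of finitely supported sequences $s=(s_1,s_2,\dotsc)$ in $\N=\{0,1,\dotsc\}$. Let $\Hils\defeq\ell^2(S)$, with standard basis $(\xi_s)_{s\in S}$. We view $\N^n$ as a subset of $S$ and put $\Hils_n\defeq\ell^2(\N^n)\subseteq\Hils$. An operator $x$ on $\Hils_n$ acts on $\Hils$ as $x\otimes1$, that is, on the first $n$ letters only. Let $K_n\subseteq\Bound(\Hils)$ be the resulting copy of the compact operators on $\Hils_n$. Let $e_n\in K_n$ be the minimal projection for the word $(0,\dotsc,0)$. Define $h\in\Bound(\Hils)$ by
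\[
h\xi_s\defeq h(s)\xi_s,\qquad h(s)\defeq\sum_{k:\ s_k\text{ odd}}2^{-k}.
\]
For $n\ge1$, let $T_n\defeq h(\N^{n+1})=\{j2^{-n-1}\mid0\le j<2^{n+1}\}$. For all $n\ge1$, $t\in T_n$ and $c\in\N$, choose a word $s(n,t,c)\in\N^{n+1}$ on which $h$ has the value $t$. We arrange that all $n+1$ letters are non-zero and that different triples $(n,t,c)$ give different first letters.

Fix $n\ge1$. There are continuum many bounded functions $f\colon T_n\times\N\to\C$. So we may assign an infinite set $N_f\subseteq\N$ to each of them, such that $N_f\cap N_g$ is finite for $f\neq g$. After shrinking $N_f$, the limits
\[
\lambda_f(t)\defeq\lim_{N_f\ni c\to\infty}f(t,c)
\]
exist for all $t\in T_n$. Let $F_n$ be the set of those $f$ for which $\lambda_f$ is not constant. For $f\in F_n$, choose $t_f$ and $t_f'=t_f+2^{-n-1}$ in $T_n$ with $\lambda_f(t_f)\neq\lambda_f(t_f')$. Define a partial isometry $w_f$ on $\Hils_{n+1}$ by
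\[
w_f\xi_{s(n,t_f,c)}\defeq\xi_{(0,\dotsc,0,2c+2)},\qquad w_f\xi_{s(n,t_f',c)}\defeq\xi_{(0,\dotsc,0,2c+3)}
\]
for $c\in N_f$, and by zero on all other basis vectors. Put $p_f\defeq w_f^*w_f$.

Let $B_n\subseteq\Bound(\Hils)$ be the $\Cst$-algebra generated by $K_n$, $K_{n+1}$ and $w_f$ for $f\in F_n$. Let $I_n$ be the closure of $\sum_{m\ge n}B_m$, and let $A\defeq I_1$.

\begin{lemma}
\label{lem:ideals}
The space $A$ is a $\Cst$-algebra. Each $I_n$ is an ideal in $A$ that acts irreducibly on $\Hils$. Each non-zero ideal of $A$ contains some $I_n$.
\end{lemma}

\begin{proof}
Let $f\in F_n$. Then $w_f=e_nw_f$. Our choice of first letters ensures $K_kp_f\subseteq K_{n+1}$ for $1\le k\le n$, and $w_gp_f=w_g^*p_f=0$ for $g\in F_k$, $k<n$. If $k<n$, then $B_k$ also multiplies $K_n$ and $K_{n+1}$. Hence $B_kB_n\subseteq B_n$ for $k\le n$. So $A$ and $A_n\defeq B_1+\dotsb+B_n$ are $\Cst$-algebras and $I_n$ is an ideal. It is irreducible because it contains $K_m$ for all $m\ge n$.

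A non-zero ideal $J$ of $A$ meets some $A_n$. Since $A_n$ is faithfully represented on $\Hils_{n+1}$ and contains $K_{n+1}$, we get $K_{n+1}\subseteq J$. If $J$ contains $K_m$, then it contains $K_{m+1}$ and $w_f=e_mw_f$ for $f\in F_m$. So $I_{n+1}\subseteq J$.
\end{proof}

Thus the multiplier algebras of the non-zero ideals of $A$ act faithfully on $\Hils$, and $\Mloc(A)$ is the closure of $\bigcup\Mult(I_n)$ in $\Bound(\Hils)$.

\begin{lemma}
\label{lem:constant}
Let $u\in\Mult(I_n)$ and $f(t,c)\defeq\braket{\xi_{s(n,t,c)}}{u\xi_{s(n,t,c)}}$. Then $\lambda_f$ is constant.
\end{lemma}

\begin{proof}
Suppose that $f\in F_n$. Modulo $K_{n+1}$, the following relations hold for all $g\in F_n$:
\begin{gather*}
K_np_f=0,\qquad w_gp_f=\delta_{f,g}w_f,\qquad w_g^*p_f=0,\\
w_gK_n=0,\qquad w_g^*K_nw_f=\delta_{f,g}\C p_f.
\end{gather*}
Here we use that $N_f\cap N_g$ is finite for $f\neq g$ and that $e_nK_ne_n=\C e_n$. So the closure of $\C p_f+K_nw_f+K_{n+1}$ is a left ideal in $B_n$. Hence $p_fB_np_f\subseteq\C p_f+K_{n+1}$.

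For $m>n$, the elements of $K_m$ and $K_{m+1}$ restrict to compact operators $\Hils_{n+1}\to\Hils$. The operators $w_g$ and $w_g^*$ for $g\in F_m$ vanish on $\Hils_{n+1}$ because they require a non-zero letter in position $m+1$. So all elements of $I_{n+1}$ are compact on $\Hils_{n+1}$.

Let $y\in I_n=B_n+I_{n+1}$. The two observations show that the diagonal entries of $y$ at $s(n,t_f,c)$ and at $s(n,t_f',c)$ have the same limit for $N_f\ni c\to\infty$. For $y\defeq p_fup_f$, this says that $\lambda_f(t_f)=\lambda_f(t_f')$, a contradiction.
\end{proof}

\begin{theorem}
\label{thm:counter}
The formula $\delta(a)\defeq\ima[h,a]$ defines a $^*$-derivation of $A$. Let $\alpha\defeq\exp(2\pi\delta)$. Then
\begin{enumerate}
\item no element of $\Mloc(A)$ implements $\delta$, and $\Mloc(A)$ has an outer derivation;
\item $\alpha^m$ is properly outer for all $m\in\Z\setminus\{0\}$;
\item no power of $\alpha$ satisfies Kishimoto's condition, and $A$ does not detect ideals in $A\rtimes_\alpha\Z$.
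\end{enumerate}
\end{theorem}

\begin{proof}
The matrix units of $K_n$ are eigenvectors of $[h,\cdot\,]$, and $[h,w_f]=-t_fw_f$. So $\delta(A)\subseteq A$.

We prove (1). If $u\in\Mult(I_n)$, then Lemma~\ref{lem:constant} gives $\lambda\in\C$ such that $t-\lambda$ is a limit of diagonal entries of $h-u$ for each $t\in T_n$. Since $T_n$ has diameter at least $3/4$, we get $\norm{h-u}\ge3/8$. So $h\notin\Mloc(A)$. By irreducibility, an operator that implements $\delta$ differs from $\ima h$ by a scalar. So it cannot lie in $\Mloc(A)$. The derivation $\ima[h,\cdot\,]$ preserves each $I_n$, hence each $\Mult(I_n)$, and hence $\Mloc(A)$. It is outer there.

We prove (2). Let $J$ be a non-zero ideal and $u\in\UM(J)$. Choose $n$ with $I_n\subseteq J$ and $2^{n+1}>\abs m$. Then $u\in\Mult(I_n)$. Put $y\defeq u^*\exp(2\pi\ima mh)$. By Lemma~\ref{lem:constant}, there is $\lambda\in\C$ such that the closed numerical range of $y$ contains $\bar\lambda\exp(2\pi\ima mt)$ for all $t\in T_n$. The average of these numbers is $0$. So $0$ is in the convex hull of the spectrum of the unitary $y$. This implies $\norm{\Ad_y-\mathrm{id}}=2$ on $\Bound(\Hils)$, see \cite[Lemma~5]{KR}. Since $J$ is irreducible, the Kaplansky Density Theorem gives $\norm{\alpha^m|_J-\Ad_u}=2$.

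We prove (3). The projection $e_n$ commutes with $h$, and $\norm{he_n}\le2^{-n}$. So $e_nAe_n$ is invariant and $\norm{\alpha^m(a)-a}\le4\pi\abs m2^{-n}\norm a$ for $a\in e_nAe_n$. For large $n$, Kishimoto's condition for $\alpha^m$ fails with $D=e_nAe_n$ and $b=e_n$. The same estimate shows that the Connes spectrum of $\alpha$ is $\{1\}$. But $A$ detects ideals in $A\rtimes_\alpha\Z$ only if this spectrum is $\T$, by \cite[Theorem~2.5]{OP2}.
\end{proof}

\section{Aperiodicity without topological freeness}
\label{sec:weakly}

\begin{theorem}
\label{thm:weakly}
There is a simple, unital, nuclear $\Cst$-algebra $A$ with an automorphism $\alpha$ of order two that is outer and universally weakly inner. The resulting action of $\Z/2$ is aperiodic and has a simple crossed product, but it induces the trivial action on $\widehat A$.
\end{theorem}

\begin{proof}
Let $D\defeq\bigotimes_{n\ge1}\mathbb M_{2^n}$. Let $W_n$ be the group of diagonal matrices in $\mathbb M_{2^n}$ with entries $\pm1$, modulo scalars. The group $W\defeq\prod W_n$ is a vector space over $\Z/2$, written multiplicatively. It acts on $D$ by $\beta_\theta\defeq\bigotimes\Ad_{\theta_n}$. Let $W_0\defeq\bigoplus W_n$. If $\theta\notin W_0$, then there is a central sequence of matrix units $x_k$ with $\beta_\theta(x_k)=-x_k$. So $\beta_\theta$ is outer. Fix $\theta_0\in W\setminus W_0$.

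Let $E$ be the set of sequences $q=(q_n)$, where $q_n$ is a minimal diagonal projection in $\mathbb M_{2^n}$. For $q\in E$, let $W(q)\defeq\prod\{1,1-2q_n\}\subseteq W$. The sets $E$ and $W(q)$ have cardinality $2^{\aleph_0}$. Well-order $E$ so that all proper initial segments have smaller cardinality. By transfinite recursion, choose $\theta_q\in W(q)$ outside the subgroup generated by $W_0$, $\theta_0$ and the earlier choices. Then $\theta_0$ and the $\theta_q$ are linearly independent modulo $W_0$. Let $H$ be the subgroup generated by the products $\theta_0\theta_q$ for $q\in E$. Then
\[
H\cap W_0=\{1\},\qquad\theta_0H\cap W_0=\emptyset.
\]

Let $A\defeq D\rtimes_\beta H$, with canonical unitaries $u_\theta$. It is unital and nuclear, and it is simple by \cite[Theorem~3.1]{Ki81}. Since $W$ is Abelian, we may define $\alpha\in\Aut(A)$ by $\alpha|_D\defeq\beta_{\theta_0}$ and $\alpha(u_\theta)\defeq u_\theta$.

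Suppose that a unitary $y\in A$ implements $\alpha$. It has a non-zero Fourier coefficient $y_\theta\in D$ for some $\theta\in H$, and $y_\theta\beta_\theta(d)=\beta_{\theta_0}(d)y_\theta$ for all $d\in D$. Since $D$ has trivial centre, $y_\theta$ is a multiple of a unitary. So $\beta_{\theta_0\theta}$ is inner, which contradicts $\theta_0\theta\notin W_0$. Thus $\alpha$ is outer.

Now let $A$ act on a Hilbert space with a cyclic unit vector $\xi$. Choose $q\in E$ with $\braket{\xi}{q_n\xi}\le2^{-n}$ for all $n$. Form the projections
\[
z_N\defeq\prod_{n\ge N}(1-q_n),\qquad z\defeq\sup_Nz_N
\]
in the weak closure $A''$. Then $z$ commutes with each $u_\theta$ and with each tensor factor of $D$. Moreover, $z\xi=\xi$ because $\braket{\xi}{z_N\xi}\ge1-2^{1-N}$. Hence $z=1$. Represent the components of $\theta_q$ by $r_n\in\{1,1-2q_n\}$. The symmetries $r_1r_2\dotsm r_k$ are eventually constant on the range of each $z_N$. So they converge strongly to a symmetry $r\in A''$. It implements $\beta_{\theta_q}$ on $D$ and commutes with each $u_\theta$. Therefore, $ru_{\theta_0\theta_q}\in A''$ implements $\alpha$.

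Each non-zero central projection of $A^{**}$ dominates the central support of a cyclic representation. So the implementing unitaries for a maximal disjoint family of cyclic representations add up to a unitary in $A^{**}$ that implements $\alpha$. In particular, $\alpha$ acts trivially on $\widehat A$. Outer actions on simple $\Cst$-algebras are aperiodic and have simple reduced crossed products by \cite{Ki81}.
\end{proof}

\begin{example}
\label{exa:last}
For $s,t\in[0,1]$, let $f_t(s)\defeq\pi\exp((1+t)(s-t))$. Let $X\defeq[0,1]\times\T^{[0,1]}$, with coordinates $s$ and $(z_t)_{t\in[0,1]}$. Let $\Z$ act on $X$ by fixing $s$ and rotating $z_t$ by the angle $f_t(s)$. So $A\defeq\textup C(X)\rtimes\Z$ contains $\textup C[0,1]$ in its centre, and its canonical unitary $u$ satisfies $uz_tu^*=\exp(\ima f_t)z_t$. Let $\alpha$ fix $\textup C(X)$ and map $u$ to $-u$.

An irreducible representation restricts on $\textup C[0,1]$ to evaluation at some $s$. Since $f_s(s)=\pi$, the unitary $z_s$ implements $\alpha$ in this representation. So $\alpha$ acts trivially on $\widehat A$.

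We claim that $\alpha$ is purely universally weakly outer. The product of Lebesgue measure and Haar measure gives a faithful trace $\tau$ on $A$. Suppose that a unitary in $J^{**}$ implements $\alpha|_J$ for a non-zero invariant ideal $J$. Its image $y$ in $\pi_\tau(A)''$ is non-zero and satisfies $uyu^*=-y$. So $\Ad_u$ has the eigenvalue $-1$ on $L^2(A,\tau)$. But $\Ad_u$ is a direct sum of multiplication operators on $L^2[0,1]$ by functions $\exp(\ima\sum n_tf_t)$, for finitely supported families of integers $(n_t)$. The sum $\sum n_tf_t$ is either zero or a non-constant analytic function. In neither case is $-1$ an eigenvalue. This proves the claim.
\end{example}

\begin{theorem}
\label{thm:strict}
None of the four implications in Proposition~\textup{\ref{pro:chain}} can be reversed for general $\Cst$-algebras.
\end{theorem}

\begin{proof}
The counterexamples are, in order, Example~\ref{exa:last}, Theorem~\ref{thm:weakly}, Theorem~\ref{thm:counter}, and Elliott's example in \cite[Example~2.14]{KM}.
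\end{proof}

\end{document}
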